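\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Hessian comparison under a lower Ricci bound]{A Hessian comparison theorem and a Michael--Simon inequality under a lower Ricci bound, with applications to gradient estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a lower bound on the Ricci curvature gives two tools that have so far required stronger curvature assumptions. The first is a cut-off function whose Hessian has trace bounded from below on every tangent hyperplane. The second is the $L^2$ Michael--Simon Sobolev inequality on arbitrary immersed hypersurfaces. The constants depend only on the dimension, and the manifold may be collapsed. As applications, we prove the Cheng--Yau estimate for $\Delta_pv+bv^q+cv^r=0$ with a constant of the optimal order as $p\to1$, an interior mean curvature bound for the inverse mean curvature flow, and the Bombieri--De Giorgi--Miranda gradient estimate for minimal graphs. Each of these assumes only a lower Ricci bound.
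\end{abstract}

\maketitle
\leftline{\quad Key words: Gradient estimate; Ricci curvature; Michael--Simon inequality}
\leftline{\quad MSC 2020: 53C21; 58J05; 35J92; 53C42}

\section{Introduction}

Let $(M^n,g)$ be a complete Riemannian manifold with $\ric_g\ge-(n-1)\kappa g$, where $\kappa\ge0$. Cheng and Yau \cite{CY} proved that a positive harmonic function $v$ on a geodesic ball $B_R(o)$ satisfies
\begin{equation}\label{CY}
\sup_{B_{R/2}(o)}\frac{|\nabla v|}{v}\le C\,\frac{1+\sqrt\kappa R}{R},
\end{equation}
with $C=C(n)$. Their proof uses the Ricci curvature twice: in Bochner's formula, and in the Laplacian comparison theorem, which supplies a cut-off function.

For quasilinear equations the second step breaks down. Consider
\begin{equation}\label{eq}
\Delta_pv+bv^q+cv^r=0,\qquad v>0,\quad p>1,\quad q\le r .
\end{equation}
The principal part of the linearized operator is a multiple of
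\begin{equation}\label{L}
\Delta-t\,\nabla^2(e,e),
\end{equation}
where $t=2-p$ and $e$ is the unit normal to the level sets. The inverse mean curvature flow leads to the same operator with $t=1$, and the minimal surface equation to $t=|\nabla u|^2/(1+|\nabla u|^2)$. A Ricci bound does not control \eqref{L} on the distance function.

Let us recall how this difficulty has been treated. Kotschwar and Ni \cite{KN} assumed a lower bound on the \emph{sectional} curvature. They proved \eqref{CY} for $p$-harmonic functions with $C=O(1/(p-1))$ as $p\to1$. This rate is the one needed in R.~Moser's construction \cite{Mo} of the inverse mean curvature flow. Wang and Zhang \cite{WZ} proved \eqref{CY} under a Ricci bound by Nash--Moser iteration. Their method was extended to the Lane--Emden equation by He, Wang and Wei \cite{HWW}, and to \eqref{eq} by He, Ma and Wang \cite{HMW}, whose paper is our starting point. For the optimal Liouville theorems that followed, see \cite{HSW1,HSW2}. The iteration uses the ellipticity of \eqref{L} in the direction $e$, and it does not give the rate $1/(p-1)$. The estimates of Sung and Wang \cite{SW} and of Mari, Rigoli and Setti \cite{MRS} have this rate under a Ricci bound, but they are global. At $p=1$, the interior estimate of Huisken and Ilmanen \cite{HI} assumes a distance-like function with an upper Hessian bound.

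The situation for minimal graphs is similar. The gradient estimate of Bombieri, De Giorgi and Miranda \cite{BDM} has counterparts under a sectional curvature bound \cite{RSS}, under an intermediate Ricci bound \cite{CGMR}, and under a Ricci bound together with a lower volume bound \cite{D1}. When only $\ric_g\ge0$ is assumed, Ding \cite{D2} obtained a gradient bound for graphs of sufficiently small linear growth. The classical proof rests on the Sobolev inequality of Michael--Simon \cite{MS} and Allard \cite{Al}. On manifolds that inequality is known under sectional curvature assumptions, by Hoffman and Spruck \cite{HS} and Brendle \cite{Br}; see \cite{MW} for intermediate Ricci curvature.

We show that a lower Ricci bound is enough in all of these problems. The distance function has to be replaced, and our first main theorem provides the replacement.

\begin{thm}\label{thm1}
Let $(M^n,g)$, $n\ge2$, be complete with $\ric_g\ge-(n-1)\kappa g$, and let $\kappa R^2\le1$. For every $o\in M$ there is $\eta\in C_0^\infty(B_R(o))$ such that $0\le\eta\le2$, $\eta\ge1$ on $B_{R/2}(o)$, and
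\begin{equation}\label{main}
\Delta\eta-\nabla^2\eta(e,e)\ \ge\ \frac{|\nabla\eta|^2}{C_0}-\frac{C_0}{R^2}
\end{equation}
for every unit vector $e\in TM$. The constant $C_0$ depends only on $n$.
\end{thm}

The left-hand side is the trace of $\nabla^2\eta$ on the hyperplane $e^\perp$. We do not claim a bound for $|\nabla\eta|$. In applications, the positive term on the right takes the place of such a bound.

Our second main theorem is a Michael--Simon inequality.

\begin{thm}\label{thm2}
Let $(M^n,g)$, $n\ge3$, be complete with $\ric_g\ge-(n-1)\kappa g$, and let $\kappa R^2\le1$. Let $\Sigma$ be a smooth hypersurface immersed in $B_R(o)$, with mean curvature $H$. For a compactly supported Lipschitz function $\phi$ on $\Sigma$ put
\[
\cE(\phi)=\int_\Sigma|\nabla^\Sigma\phi|^2+(H^2+R^{-2})\phi^2,\qquad \vartheta=\frac{\vol B_R(o)}{R^n}.
\]
Then
\begin{equation}\label{FK}
\int_\Sigma\phi^2\le C(n)\,\vartheta^{-\frac2{n-1}}\,\big|\{\phi\ne0\}\big|^{\frac2{n-1}}\,\cE(\phi),
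\end{equation}
where $|\cdot|$ is the area on $\Sigma$. If $n\ge4$, then
\begin{equation}\label{Sob}
\Big(\int_\Sigma|\phi|^{\frac{2(n-1)}{n-3}}\Big)^{\frac{n-3}{n-1}}\le C(n)\,\vartheta^{-\frac2{n-1}}\,\cE(\phi).
\end{equation}
\end{thm}

\begin{rem}
Suppose that $\ric_g\ge0$ and that $M$ has Euclidean volume growth. Letting $R\to\infty$, we obtain both inequalities on every immersed hypersurface of $M$, without the term $R^{-2}\phi^2$ and with $\vartheta=\lim R^{-n}\vol B_R$. No such result holds in codimension two. Indeed, the Eguchi--Hanson space is Ricci-flat, has Euclidean volume growth, and contains a closed minimal surface.
\end{rem}

From Theorem \ref{thm1} and the maximum principle we get a Cheng--Yau estimate that is uniform in $p$.

\begin{thm}\label{thm3}
Let $(M^n,g)$ be complete with $\ric_g\ge-(n-1)\kappa g$. Let $1<p\le2$ and $1<\alpha<\frac{n+3}{n-1}$, and let $F\in C^\infty(0,\infty)$ satisfy
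\begin{equation}\label{F}
sF'(s)\le\alpha(p-1)F(s)\qquad\text{for all }s>0.
\end{equation}
If $v$ is a positive $C^1$ weak solution of $\Delta_pv+F(v)=0$ on $B_R(o)$, then
\[
\sup_{B_{R/2}(o)}\frac{|\nabla v|}{v}\le\frac{C(n,\alpha)}{p-1}\cdot\frac{1+\sqrt\kappa R}{R}.
\]
\end{thm}

\begin{rem}
To our knowledge this is new even for $F=0$. The function $|x|^{-(n-p)/(p-1)}$ on $\R^n$ shows that the factor $1/(p-1)$ is optimal. For $F(s)=bs^q+cs^r$, condition \eqref{F} holds in each of the regions $W_1,W_2,W_3$ of \cite[Theorem 1.1]{HMW}, with $\alpha=\frac{n+1}{n-1}$, $\frac q{p-1}$ and $\frac r{p-1}$ respectively.
\end{rem}

The level set equation of the inverse mean curvature flow is
\begin{equation}\label{imcf}
\di\Big(\frac{\nabla u}{|\nabla u|}\Big)=|\nabla u|,
\end{equation}
so that $|\nabla u|$ is the mean curvature of the level sets.

\begin{cor}\label{cor4}
Let $(M^n,g)$ be complete with $\ric_g\ge-(n-1)\kappa g$. Assume that on $B_R(o)$ the function $u$ is one of the following:
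\begin{enumerate}
\item a smooth solution of \eqref{imcf} with nonvanishing gradient;
\item a locally uniform limit, as $p\to1$, of functions $-(p-1)\log v_p$ with $v_p$ positive and $p$-harmonic;
\item a locally uniform limit, as $\eps\to0$, of smooth solutions of the Huisken--Ilmanen regularization
\[
\di\Big(\frac{\nabla u_\eps}{\sqrt{|\nabla u_\eps|^2+\eps^2}}\Big)=\sqrt{|\nabla u_\eps|^2+\eps^2}.
\]
\end{enumerate}
Then $u$ is locally Lipschitz, and $|\nabla u|\le C(n)(1+\sqrt\kappa R)/R$ almost everywhere on $B_{R/2}(o)$.
\end{cor}

From Theorem \ref{thm2} we get the Bombieri--De Giorgi--Miranda estimate, in the same form as in $\R^n$.

\begin{thm}\label{thm5}
Let $(M^n,g)$ be complete with $\ric_g\ge-(n-1)\kappa g$, and let $u$ be a smooth solution of
\begin{equation}\label{mse}
\di\Big(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\Big)=0
\end{equation}
on $B_R(o)$. Then
\[
|\nabla u|(o)\le\exp\Big\{C(n)\Big(1+\frac{1+\sqrt\kappa R}{R}\big(u(o)-\inf_{B_R(o)}u\big)\Big)\Big\}.
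\]
In particular, if $\ric_g\ge0$ and $u$ is an entire solution with $u\ge-a\,d(\cdot,o)-a'$ for some constants $a,a'\ge0$, then $|\nabla u|\le e^{C(n)(1+a)}$ on $M$.
\end{thm}

Thus linear growth implies a bounded gradient on every complete manifold with $\ric_g\ge0$. The additional assumptions in \cite{CGMR,D1,D2} are not needed for this conclusion.

Both main theorems come from one integral inequality, Lemma \ref{key}. We encode a distribution of hyperplanes by a tensor $S\ge0$, and apply Bochner's formula to the potential of $\tr S$, weighted by a negative power of that potential. When $S$ is carried by a closed minimal hypersurface, the unweighted identity is the two-sided Reilly formula that underlies the eigenvalue estimate of Choi and Wang \cite{CW}. An auxiliary Poisson equation is used in a related way by De Lellis and Topping \cite{DT}, and powers of a Green function serve as weights in Colding's monotonicity formulas \cite{Co}.

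The paper is arranged as follows. Section 2 collects standard consequences of the Ricci bound. In Section 3 we prove the integral inequality and Theorems \ref{thm1} and \ref{thm2}. The gradient estimates are proved in Section 4.

\section{Preliminary}

All manifolds are connected and without boundary. By scaling, in Sections 2 and 3 we may assume
\[
R=1,\qquad \cR:=\ric_g+(n-1)g\ge0 .
\]
We write $B_r=B_r(o)$, $V=\vol B_1$ and $N=\max\{n,3\}$. The letter $C$ denotes positive constants depending only on $n$. The letter $K$ denotes constants that may also depend on the metric and on the functions at hand; these never enter the final estimates. Integrals are over $M$ unless stated otherwise.

We use Bochner's formula in divergence form:
\begin{equation}\label{boch}
\di\big((\nabla^2f-\Delta f\,g)\nabla f\big)=|\nabla^2f|^2-(\Delta f)^2+\ric(\nabla f,\nabla f).
\end{equation}
Let $\zeta$ be locally Lipschitz, and suppose that $\zeta$ or $f$ has compact support. Multiplying \eqref{boch} by $\zeta^2$, integrating by parts and using Young's inequality, we get
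\begin{equation}\label{cacc}
\int\zeta^2\big(|\nabla^2f|^2+\cR(\nabla f,\nabla f)\big)\le C\int\zeta^2(\Delta f)^2+(\zeta^2+|\nabla\zeta|^2)|\nabla f|^2 .
\end{equation}

Next we recall the cut-off function of Cheeger and Colding.

\begin{lem}[{\cite[Theorem 6.33]{CC}}]\label{cut}
There is $\psi\in C_0^\infty(B_1)$ with $0\le\psi\le1$, $\psi=1$ on $B_{2/3}$, and $|\nabla\psi|+|\Delta\psi|\le C$.
\end{lem}

We also need some properties of the resolvent. Let $P_t$ be the heat semigroup.

\begin{lem}\label{res}
Let $\mu\in C_0^\infty(B_2)$ be nonnegative, with $m=\int\mu>0$, and let $z=\int_0^\infty e^{-t}P_t\mu\,dt$. Then $z$ is smooth, positive and bounded, and
\begin{equation}\label{z}
-\Delta z+z=\mu,\qquad\int z\le m .
\end{equation}
For every $s>0$,
\begin{equation}\label{tail}
\int_{\{z>s\}}z\le Cm\Big(\frac m{sV}\Big)^{\frac2{N-2}}.
\end{equation}
Moreover $|\nabla z|\le Kz$, and $|\nabla^2z|^2+\cR(\nabla z,\nabla z)$ is integrable.
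\end{lem}

\begin{proof}
The assertions up to \eqref{z} are standard. The Li--Yau bound \cite{LY} for the heat kernel gives $p_t(x,y)\le C/\vol B_{\sqrt t}(y)$ for $t\le1$. By volume comparison and the maximum principle, it follows that
\[
P_t\mu\le C\min\{t,1\}^{-N/2}m/V\qquad\text{for all }t>0 .
\]
Hence $\int_{t_0}^\infty e^{-t}P_t\mu\,dt\le C't_0^{1-N/2}m/V$ for $t_0\le1$, where $C'=C'(n)$. Define $t_0$ by $C't_0^{1-N/2}m/V=s/2$. If $t_0>1$, then \eqref{tail} follows from \eqref{z}. If $t_0\le1$, then $z\le2\int_0^{t_0}P_t\mu\,dt$ on $\{z>s\}$. Thus $\int_{\{z>s\}}z\le2t_0m$, which is \eqref{tail}.

Away from the support of $\mu$, the function $z(x)\cos t$ is positive and harmonic on $M\times(-1,1)$. So \eqref{CY} bounds $|\nabla z|/z$ outside a compact set, and therefore on $M$. The last assertion follows from \eqref{cacc} with cut-off functions $\zeta\uparrow1$.
\end{proof}

On a complete manifold, $\int\di X=0$ whenever $X$ and $\di X$ are integrable. Together with Lemma \ref{res}, this justifies every integration by parts involving $z$ below.

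\section{Proof of Main Theorems}

We first prove the integral inequality. It shows that for each smooth distribution of hyperplanes some function satisfies \eqref{main} on average. A duality argument then gives a single weak solution for all hyperplanes, which we regularize. Finally, we prove Theorem \ref{thm2} by concentrating the distribution on a hypersurface.

\subsection{Integral inequality}

Let $\cS$ be the set of nonzero, smooth, nonnegative symmetric $2$-tensors with compact support in $B_2$. For $S\in\cS$ put
\[
\mu=\tr S,\qquad m=\int\mu,\qquad T=\mu g-S .
\]
Then $T\ge0$ and $\la T,S\ra\ge0$. If $S=\mu\,e\otimes e$ with $|e|=1$, then
\[
\la T,\nabla^2f\ra=\mu\big(\Delta f-\nabla^2f(e,e)\big).
\]
Let $z$ be given by Lemma \ref{res}, and set
\[
\gamma=1+\frac1{2n},\quad w=1+z,\quad \xi=w^{1-\gamma},\quad Y=\nabla z,\quad E=\nabla^2z+S-\frac zn\,g .
\]
Note that $0<\xi\le1$, and that $\tr E=0$ by \eqref{z}. Define $\cA=A_1+A_2+A_3+A_4$, where
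\begin{align*}
A_1&=\int w^{-\gamma}|E|^2,&A_2&=\int w^{-\gamma}\cR(Y,Y),\\
A_3&=\int w^{-\gamma-2}|Y|^4,&A_4&=\int w^{-\gamma-1}|Y|^2\mu .
\end{align*}
These four numbers are finite and nonnegative. Since $w\ge1$,
\begin{equation}\label{A4}
\int\mu|\nabla\xi|^2\le A_4 .
\end{equation}

\begin{lem}\label{key}
For every $S\in\cS$,
\[
\int\la T,\nabla^2\xi\ra\ \ge\ C^{-1}\cA-Cm .
\]
\end{lem}

\begin{proof}
By the definition of $E$ and \eqref{z},
\begin{equation}\label{newton}
\nabla^2z-\Delta z\,g=E+T-\frac{n-1}n\,z\,g .
\end{equation}
Pair this with $\nabla^2z=E-S+\frac zng$. The result is
\[
|\nabla^2z|^2-(\Delta z)^2=\la T,\nabla^2z\ra+|E|^2-\frac{n-1}nz^2-\la E,S\ra+\frac{n-1}nz\mu .
\]
On the other hand,
\[
\la T,\nabla^2z\ra=-\la E,S\ra+\frac{n-1}nz\mu-\la T,S\ra .
\]
We eliminate $\la E,S\ra$ between these two identities and use \eqref{boch}:
\begin{equation}\label{id}
\begin{split}
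\di\Big(EY+TY-\frac{n-1}nzY\Big)={}&2\la T,\nabla^2z\ra+|E|^2+\la T,S\ra\\
&-\frac{n-1}nz^2+\ric(Y,Y).
\end{split}
\end{equation}
Multiply \eqref{id} by $w^{-\gamma}$ and integrate by parts. Since
\[
2n\nabla^2\xi=-w^{-\gamma}\nabla^2z+\gamma w^{-\gamma-1}Y\otimes Y,
\]
we obtain
\begin{equation}\label{id2}
\begin{split}
4n\int\la T,\nabla^2\xi\ra={}&\int w^{-\gamma}\Big(|E|^2+\la T,S\ra+\ric(Y,Y)-\frac{n-1}nz^2\Big)\\
&+\gamma\int w^{-\gamma-1}\Big(T(Y,Y)+\frac{n-1}nz|Y|^2-E(Y,Y)\Big).
\end{split}
\end{equation}

Put
\[
I=\int w^{-\gamma-1}E(Y,Y),\qquad J=\int w^{-\gamma}|Y|^2 .
\]
Testing \eqref{z} with $1-\xi\in[0,1]$ gives $J\le2nm$. Also $\int w^{-\gamma}z^2\le\int z\le m$. Dropping nonnegative terms in \eqref{id2}, we find
\begin{equation}\label{id3}
4n\int\la T,\nabla^2\xi\ra\ge A_1+A_2-\gamma I-Cm .
\end{equation}

It remains to estimate $I$. We have
\[
\di(|Y|^2Y)=2E(Y,Y)-2S(Y,Y)+\frac{n+2}nz|Y|^2-\mu|Y|^2 .
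\]
Multiply by $w^{-\gamma-1}$ and integrate by parts. As $S\ge0$ and $z\le w$, this gives
\[
2I\ge(\gamma+1)A_3+A_4-2J\ge2A_3+A_4-2J .
\]
Since $E$ is trace free, $|E(Y,Y)|\le\sqrt{(n-1)/n}\,|E||Y|^2$. Hence
\[
2I\le\frac{n-1}nA_1+A_3 .
\]
The last two inequalities imply\begin{equation}\label{id4}
A_3+A_4\le\frac{n-1}nA_1+2J,\qquad I\le\frac{n-1}nA_1+J .
\end{equation}
By the choice of $\gamma$ we have $1-\gamma\frac{n-1}n\ge\frac1{2n}$. So the right-hand side of \eqref{id3} is at least $\frac1{2n}A_1+A_2-Cm$. The first inequality in \eqref{id4} completes the proof.
\end{proof}

The next lemma shows that $\cA$ controls the Hessian of the Cheeger--Colding function $\psi$ along the given hyperplanes.

\begin{lem}\label{err}
Let $S\in\cS$ satisfy $m=V$. Then
\[
\Big|\int\la T,\nabla^2\psi\ra\Big|\le C\big(\cA^{3/4}V^{1/4}+V\big).
\]
\end{lem}

\begin{proof}
Polarizing \eqref{boch} and integrating gives
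\[
\int\la\nabla^2z-\Delta z\,g,\nabla^2\psi\ra+\ric(Y,\nabla\psi)=0 .
\]
We substitute \eqref{newton}, and use $\int\la Y,\nabla\psi\ra=-\int z\Delta\psi$ and $\int z|\Delta\psi|\le CV$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e1}
\begin{split}
\Big|\int\la T,\nabla^2\psi\ra\Big|&\le\Big|\int\la E,\nabla^2\psi\ra+\cR(Y,\nabla\psi)\Big|+CV\\
&\le\cA^{1/2}Q^{1/2}+CV,
\end{split}
\end{equation}
where $Q=\int w^\gamma\big(|\nabla^2\psi|^2+\cR(\nabla\psi,\nabla\psi)\big)$. Now \eqref{cacc}, with $f=\psi$ and $\zeta=w^{\gamma/2}$, yields
\[
Q\le C\int_{B_1}\big(w^\gamma+w^{\gamma-2}|Y|^2\big)\le C\int_{B_1}w^{3\gamma-2}+CA_3^{1/2}\Big(\int_{B_1}w^{3\gamma-2}\Big)^{1/2}.
\]
Here $3\gamma-2=1+\tau$ with $\tau=\frac3{2n}<\frac2{N-2}$. By \eqref{z} and \eqref{tail},
\[
\int z^{1+\tau}=\tau\int_0^\infty s^{\tau-1}\Big(\int_{\{z>s\}}z\Big)ds\le CV .
\]
Thus $Q\le C(V+\cA^{1/2}V^{1/2})$, and the lemma follows from \eqref{e1}.
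\end{proof}

\subsection{A weak solution by duality}

Let $\mathcal C$ be the convex set of smooth functions $\varphi$ on $M$ with $3\psi\le\varphi\le3\psi+1$. For a constant $C_1>0$ define
\[
\Phi(S,\varphi)=\int\varphi\,\di\di T-\int\mu\Big(\frac{|\nabla\varphi|^2}{C_1}-C_1\Big).
\]
This is linear in $S$ and concave in $\varphi$, and it makes sense for $\varphi\in W^{1,2}_{loc}(B_2)$.

\begin{lem}\label{weak}
There are $C_1=C_1(n)$ and $\varphi\in W^{1,2}_{loc}(B_2)$ such that $3\psi\le\varphi\le3\psi+1$ and $\Phi(S,\varphi)\ge0$ for all $S\in\cS$.
\end{lem}

\begin{proof}
\emph{Step 1: one tensor.} We claim that for each $S\in\cS$ there is $\varphi\in\mathcal C$ with $\Phi(S,\varphi)>0$. By linearity we may assume $m=V$. Take $\varphi=3\psi+\xi$. Lemmas \ref{key} and \ref{err} and Young's inequality give
\[
\int\la T,\nabla^2\varphi\ra\ge C^{-1}\cA-Cm .
\]
By \eqref{A4}, $\int\mu|\nabla\varphi|^2\le2\cA+Cm$. The claim follows once $C_1(n)$ is large.

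\emph{Step 2: finitely many tensors.} Given $S_1,\dots,S_k\in\cS$, consider the convex set
\[
D=\{t\in\R^k:\text{ there is }\varphi\in\mathcal C\text{ with }t_i\le\Phi(S_i,\varphi)\text{ for all }i\}.
\]
Suppose that $D$ does not meet $(0,\infty)^k$. By the separation theorem there are $\lambda_i\ge0$, not all zero, with $\sum\lambda_it_i\le0$ on $D$. Then $\Phi(\sum\lambda_iS_i,\varphi)\le0$ for all $\varphi\in\mathcal C$, contrary to Step 1. Hence there is $\varphi_k\in\mathcal C$ with $\Phi(S_i,\varphi_k)>0$ for $i=1,\dots,k$.

\emph{Step 3: all tensors.} Choose a sequence $(S_i)$ in $\cS$ such that each $S\in\cS$ is a $C^2$ limit of members of the sequence supported in a common compact subset of $B_2$. Let $\varphi_k$ be given by Step 2. Since $0\le\varphi_k\le4$, the inequality $\Phi(S_i,\varphi_k)>0$ bounds $\int(\tr S_i)|\nabla\varphi_k|^2$ independently of $k\ge i$. So $(\varphi_k)$ is bounded in $W^{1,2}_{loc}(B_2)$. Let $\varphi$ be the weak limit of a subsequence. By lower semicontinuity, $\Phi(S_i,\varphi)\ge0$ for all $i$. By density the same holds for all $S\in\cS$.
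\end{proof}

\subsection{Regularization: proof of Theorem \ref{thm1}}

We smooth $\varphi$ by the Riemannian convolution of Greene and Wu \cite{GW}. The curvature of $M$ produces an error term, which we remove by averaging over many scales.

\begin{proof}
Lemma \ref{weak} says that, in the sense of distributions on $B_2$,
\begin{equation}\label{dist}
\Delta\varphi\,g-\nabla^2\varphi\ge\Big(\frac{|\nabla\varphi|^2}{C_1}-C_1\Big)g .
\end{equation}
So $\Delta\varphi\,g-\nabla^2\varphi+C_1g$ is a nonnegative tensor-valued measure, with trace
\[
\lambda=(n-1)\Delta\varphi+nC_1\ge0 .
\]
It follows that $\nabla^2\varphi$ is a measure and that $|\nabla^2\varphi|\le C(\lambda+\vol)$.

Locally, $\lambda$ is the Laplacian of a bounded function. By the Riesz decomposition, its Green potentials on small balls are bounded. Near its pole the Green function is comparable to $d^{2-n}$, or to $\log(1/d)$ if $n=2$. Therefore, for small $\eps_0>0$,
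\begin{equation}\label{dini}
\sup_{x\in B_{3/2}}\int_0^{\eps_0}\eps^{2-n}\lambda(B_\eps(x))\,\frac{d\eps}\eps<\infty .
\end{equation}

Fix a smooth radial probability density $\rho$ with compact support in the unit ball of $\R^n$. For $x\in B_{3/2}$ and $\eps\le\eps_0$ define
\[
\varphi_\eps(x)=\int_{T_xM}\varphi(\exp_x\eps X)\,\rho(X)\,dX .
\]
This function is smooth if $\eps_0$ is small.

Let $e\in T_xM$ be a unit vector, let $x(t)=\exp_xte$, and let $X(t)$ be the parallel translate of $X$ along $x(t)$. Put $y(t)=\exp_{x(t)}\eps X(t)$, and let $P$ be parallel transport from $x$ to $y(0)$. The vector $y'(0)$ is the final value of a Jacobi field with initial value $e$ and zero initial derivative. The vector $\nabla_ty'(0)$ depends smoothly on $\eps X$ and vanishes when $\eps X=0$. Hence
\[
|y'(0)-Pe|\le K\eps^2,\qquad|\nabla_ty'(0)|\le K\eps .
\]
Differentiating under the integral gives
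\begin{align*}
d\varphi_\eps(e)&=\int d\varphi(y'(0))\,\rho\,dX,\\
\nabla^2\varphi_\eps(e,e)&=\int\Big(\nabla^2\varphi\big(y'(0),y'(0)\big)+d\varphi\big(\nabla_ty'(0)\big)\Big)\rho\,dX .
\end{align*}
These formulas hold for any distribution $\varphi$, because each term is a pairing with a smooth compactly supported tensor.

Now sum the second formula over an orthonormal basis of a hyperplane $\Pi\subset T_xM$. We replace $y'(0)$ by $Pe$, estimate the errors as above, and apply \eqref{dist} on the hyperplanes $P\Pi$. This gives
\begin{align*}
\tr_\Pi\nabla^2\varphi_\eps\ge{}&\int\Big(\frac{|\nabla\varphi|^2}{C_1}-C_1-K\eps|\nabla\varphi|-K\eps^2\Big)\rho\,dX\\
&-K\eps^{2-n}\lambda(B_\eps(x)).
\end{align*}
For small $\eps_0$, the first formula gives $|\nabla\varphi_\eps|^2\le2\int|\nabla\varphi|^2\rho\,dX$. After decreasing $\eps_0$ once more, we have
\begin{equation}\label{moll}
\tr_\Pi\nabla^2\varphi_\eps\ge\frac{|\nabla\varphi_\eps|^2}{4C_1}-C_1-1-K\eps^{2-n}\lambda(B_\eps(x)).
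\end{equation}

For $0<\eps_1<\eps_0$ let
\[
\bar\varphi=\frac1{\log(\eps_0/\eps_1)}\int_{\eps_1}^{\eps_0}\varphi_\eps\,\frac{d\eps}\eps .
\]
By \eqref{dini}, the corresponding average of the last term in \eqref{moll} tends to zero uniformly as $\eps_1\to0$. So for small $\eps_1$, Jensen's inequality yields
\[
\tr_\Pi\nabla^2\bar\varphi\ge\frac{|\nabla\bar\varphi|^2}{4C_1}-C_1-2
\]
for all tangent hyperplanes $\Pi$ over $B_{3/2}$. We also have $0\le\bar\varphi\le4$. If $\eps_0$ was taken small, then $\bar\varphi\ge3$ on $B_{1/2}$ and $\bar\varphi\le1$ outside a compact subset of $B_1$.

Choose a smooth convex function $\chi$ with $\chi(t)=0$ for $t\le1$ and $\chi(t)=t-2$ for $t\ge3$. Set $\eta=\chi(\bar\varphi)$, extended by zero. Since $\chi''\ge0$ and $0\le\chi'\le1$, the function $\eta$ has all the required properties, with $C_0=4C_1+2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

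Passing to a double cover changes only the constants, so we may assume that $\Sigma$ has a unit normal field $\nu$. By approximation, it suffices to prove \eqref{FK} for smooth $\phi\not\equiv0$. Write
\[
a=|\{\phi\ne0\}|,\qquad m_0=\int_\Sigma\phi^2,\qquad\cE=\cE(\phi),\qquad\Lambda=\cE/m_0\ge1 .
\]
Multiplying $\phi$ by a constant changes neither $a$ nor $\Lambda$. We may therefore arrange that
\begin{equation}\label{norm}
\Lambda\,(m_0/V)^{\frac2{n-2}}=\delta,
\end{equation}
where $\delta=\delta(n)\in(0,1)$ will be fixed below. In this proof, $o(1)$ refers to $\eps\to0$ with $\Sigma$ and $\phi$ fixed.

\medskip
\emph{Step 1: thickening the hypersurface.} Let $\rho_\eps(s)$ be a smooth probability density with compact support in $(-\eps,\eps)$. Near $\operatorname{supp}\phi\times[-\eps,\eps]$, the map $(y,s)\mapsto\exp_ys\nu(y)$ is a local diffeomorphism. Its Jacobian is $1+o(1)$, and its multiplicity is bounded independently of $\eps$. We pull back the metric by this map, and let $S\in\cS$ be the sum over preimages of
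\[
\phi(y)^2\rho_\eps(s)\,ds\otimes ds .
\]
Then $m=m_0+o(1)$, and $T$ is the sum over preimages of $\phi^2\rho_\eps(g-ds\otimes ds)$. The divergence of this last tensor is
\[
\phi\rho_\eps\,\big(2\,d\phi-\phi\,(\Delta s)\,ds\big).
\]
No derivative of $\rho_\eps$ appears here, and $|\Delta s|=|H|+o(1)$. By the Cauchy--Schwarz inequality and \eqref{A4},
\[
\int\la T,\nabla^2\xi\ra=-\int\la\di T,d\xi\ra\le\big(4\cE+o(1)\big)^{1/2}A_4^{1/2}.
\]
Lemma \ref{key} now shows that, for small $\eps$,
\begin{equation}\label{AE}
\cA\le C\cE=C\Lambda m_0 .
\end{equation}

Let $k(s)=\int_{-\infty}^s\rho_\eps$ and $\theta=k(1-k)$. Then $\theta$ is supported in $(-\eps,\eps)$, and
\[
0\le\theta\le\frac14,\qquad|\theta'|\le\rho_\eps,\qquad\int_\R\theta\rho_\eps\,ds=\frac16 .
\]
On $\{\phi\ne0\}\times(-\eps,\eps)$ consider the measure $d\pi=6\theta\rho_\eps\,ds\,d\sigma$, where $d\sigma$ is the area element of $\Sigma$. It has total mass $a$, and $\int\phi^2d\pi=m_0$. We split this integral according to the size of $w$.

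\medskip
\emph{Step 2: the set where $w>3$.} Put $Z=\int_{\{z>1\}}z$. Then $\vol\{z>1\}\le Z$, and $Z\le C\delta m_0/\Lambda$ by \eqref{tail} and \eqref{norm}. Test \eqref{z} with $\min\{(z-1)_+,1\}$ and use \eqref{AE}:
\[
\int_{\{w>3\}}\mu\le\int_{\{2<w<3\}}|Y|^2+Z\le C(A_3Z)^{1/2}+Z\le C\sqrt\delta\,m_0 .
\]
For small $\eps$ we have $\int_{\{w>3\}}\phi^2d\pi\le2\int_{\{w>3\}}\mu$. We fix $\delta(n)$ so small that
\begin{equation}\label{half}
\int_{\{w\le3\}}\phi^2\,d\pi\ge\frac{m_0}2 .
\end{equation}

\medskip
\emph{Step 3: the set where $w\le3$.} Restrict $w$ to the normal geodesic through a point $y$. The other sheets make nonnegative contributions to $S$, so the definition of $E$ gives
\[
w''\le|E|+z-\phi(y)^2\rho_\eps .
\]
Let $\beta=(\gamma+1)/2$. Multiply by $\theta w^{-\beta}$ and integrate in $s$. Since
\[
-\int\theta w^{-\beta}w''\,ds=\int\theta'w^{-\beta}w'\,ds-\beta\int\theta w^{-\beta-1}(w')^2\,ds,
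\]
we get
\[
\phi(y)^2\int\theta\rho_\eps w^{-\beta}ds\le\int\rho_\eps w^{-\beta}|Y|\,ds+\int_{-\eps}^\eps\big(w^{-\gamma/2}|E|+1\big)ds .
\]
Multiply by $|\phi(y)|$ and integrate over $\Sigma$. The last term contributes at most $K(\sqrt{\eps A_1}+\eps)$, which is $o(1)$ by \eqref{AE}. Hence
\[
\int|\phi|^3w^{-\beta}\,d\pi\le C(aA_4)^{1/2}+o(1)\le C(a\Lambda m_0)^{1/2}+o(1).
\]
By \eqref{half} and H\"older's inequality, letting $\eps\to0$ gives
\[
m_0\le Ca^{1/3}(a\Lambda m_0)^{1/3},\qquad\text{that is,}\qquad m_0\le Ca\Lambda^{1/2}.
\]
By \eqref{norm}, $m_0=V(\delta/\Lambda)^{(n-2)/2}$. Therefore $V\le Ca\Lambda^{(n-1)/2}$, which is \eqref{FK}.

\medskip
\emph{Step 4: the Sobolev inequality.} We use the standard truncation argument \cite{BCLS}. Let $n\ge4$ and $2^*=\frac{2(n-1)}{n-3}$. For $j\in\mathbb Z$ put
\[
\phi_j=\min\{(|\phi|-2^j)_+,2^j\},\qquad b_j=2^{j2^*}\big|\{|\phi|>2^j\}\big| .
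\]
Applying \eqref{FK} to $\phi_j$ gives $b_{j+1}\le C(b_j/V)^{2/(n-1)}\cE(\phi_j)$. Since $\sum_j\cE(\phi_j)\le\cE(\phi)$, summation gives
\[
\Big(\sum_jb_j\Big)^{\frac{n-3}{n-1}}\le CV^{-\frac2{n-1}}\cE(\phi).
\]
As $\int_\Sigma|\phi|^{2^*}\le C\sum_jb_j$, this proves \eqref{Sob}. \qed

\section{Gradient estimates}

\subsection{Proof of Theorem \ref{thm3} and Corollary \ref{cor4}}

In this subsection constants may depend on $n$ and $\alpha$, but not on $p$. Following \cite{KN,HMW}, put $u=-(p-1)\log v$. Then
\begin{equation}\label{u}
\Delta_pu=|\nabla u|^p+h(u),\qquad h(u)=(p-1)^{p-1}v^{1-p}F(v),
\end{equation}
and \eqref{F} is equivalent to $h'\ge-(\alpha-1)h$. We also allow $p=1$ and $h=0$ in the equation for $u$, which is then \eqref{imcf}. In all cases $u$ is $C^1$, and it is smooth where $\nabla u\ne0$.

On that set write
\[
G=|\nabla u|,\qquad\ell=\log G,\qquad e_1=\frac{\nabla u}G,\qquad L=\Delta-(2-p)\nabla^2(e_1,e_1).
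\]

\begin{lem}\label{pt}
There is $C_2=C_2(n,\alpha)$ such that, for $1\le p\le2$,
\[
L\ell\ge\frac{G^2}{C_2}-C_2|\nabla\ell|^2-(n-1)\kappa\qquad\text{on }\{G>0\}.
\]
\end{lem}

\begin{proof}
Complete $e_1$ to an orthonormal frame, and put $y=h(u)G^{1-p}$. We have $u_{1i}=G\ell_i$, and \eqref{u} reads
\[
\Delta u=G^2+Gy+(2-p)\la\nabla u,\nabla\ell\ra .
\]
Differentiating along $\nabla u$ and using $h'\ge-(\alpha-1)h$, we get
\[
\frac{\la\nabla u,\nabla\Delta u\ra}{G^2}\ge2G\ell_1-(\alpha-1)Gy+(2-p)\big(y\ell_1+|\nabla\ell|^2+\ell_{11}\big).
\]
The equation also gives
\[
\frac{|\nabla^2u|^2}{G^2}\ge\frac{\big(\sum_{i\ge2}u_{ii}\big)^2}{(n-1)G^2}=\frac{\big(G+y-(p-1)\ell_1\big)^2}{n-1}.
\]
Since $\frac12\Delta G^2=G^2(\Delta\ell+2|\nabla\ell|^2)$, Bochner's formula yields
\[
L\ell\ge\frac{(G+y)^2}{n-1}-(\alpha-1)Gy-4(G+|y|)|\nabla\ell|-2|\nabla\ell|^2-(n-1)\kappa .
\]
The first two terms form a positive definite quadratic form in $(G,y)$, because $0<\alpha-1<\frac4{n-1}$. Young's inequality finishes the proof.
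\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix $x_0\in B_{R/2}(o)$ with $G(x_0)>0$. Put
\[
r_0=\min\{R/4,\kappa^{-1/2}\},\qquad\delta=\frac1{C_0C_2}.
\]
Let $x_1$ be a maximum point of $(r_0-d(x,x_0))G(x)$ on $\overline{B_{r_0}(x_0)}$, and set
\[
r_1=r_0-d(x_1,x_0)>0,\qquad r_2=(1-e^{-\delta/2})r_1 .
\]
By the choice of $x_1$, we have $G\le e^{\delta/2}G(x_1)$ on $\overline{B_{r_2}(x_1)}$.

Let $\eta$ be given by Theorem \ref{thm1} on $B_{r_2}(x_1)$. Summing \eqref{main} over an orthonormal basis gives a lower bound for $\Delta\eta$. The operator $L$ is a convex combination of $\Delta$ and $\Delta-\nabla^2(e_1,e_1)$. Hence
\begin{equation}\label{Leta}
L\eta\ge\frac{|\nabla\eta|^2}{C_0}-\frac{2C_0}{r_2^2}.
\end{equation}

The function $Ge^{\delta\eta}$ is at least $e^\delta G(x_1)$ at $x_1$. It is at most $e^{\delta/2}G(x_1)$ at the points of $\overline{B_{r_2}(x_1)}$ where $\eta=0$. So its maximum over this ball is attained at an interior point $x_2$, and $G(x_2)\ge e^{-\delta}G(x_1)>0$. At $x_2$ we have $\nabla\ell=-\delta\nabla\eta$ and $L(\ell+\delta\eta)\le0$. By Lemma \ref{pt} and \eqref{Leta},
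\[
0\ge\frac{G(x_2)^2}{C_2}+\Big(\frac\delta{C_0}-C_2\delta^2\Big)|\nabla\eta|^2-\frac{2C_0\delta}{r_2^2}-(n-1)\kappa .
\]
The coefficient of $|\nabla\eta|^2$ is zero, and $\kappa\le r_2^{-2}$. Thus $r_2G(x_2)\le C$, and
\[
r_0G(x_0)\le r_1G(x_1)\le C(n,\alpha).
\]
Since $G=(p-1)|\nabla v|/v$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
Case (1) is the preceding proof with $p=1$, $h=0$ and $\alpha=\frac{n+1}{n-1}$. Case (2) follows from Theorem \ref{thm3} by passing to the limit. In case (3), the function $u_\eps(x)-\eps t$ is a smooth solution of \eqref{imcf} on $B_R(o)\times\R$ with nonvanishing gradient. The product $M\times\R$ satisfies the same lower Ricci bound as $M$. We apply case (1) and let $\eps\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm5}}

With Theorem \ref{thm2} available, we can follow the Euclidean argument of Trudinger \cite{Tr}.

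Replacing $M$ by $M\times\R$ if necessary, assume $n\ge3$. Restrict to the ball of radius $\min\{R,\kappa^{-1/2}\}$, rescale, and replace $u$ by $u(o)-u$. We may then assume
\[
R=1,\qquad\kappa\le1,\qquad u(o)=0,\qquad u\le u_*<\infty\ \text{ on }B_1 .
\]
Let $V=\vol B_1$, $W=\sqrt{1+|\nabla u|^2}$ and $\omega=\log W$. We must show that $\omega(o)\le C(1+u_*)$.

The graph $\Sigma$ of $u$ is a minimal hypersurface of $M\times\R$, and $1/W$ is a Jacobi field on it. Hence
\begin{equation}\label{jac}
\Delta_\Sigma\omega\ge|\nabla^\Sigma\omega|^2-(n-1).
\end{equation}
Let $\mathbf B_r$ be the ball in $M\times\R$ with centre $(o,0)$. Its volume satisfies $\vol\mathbf B_1\ge V/C$. So \eqref{Sob} gives
\[
\Big(\int_\Sigma|\phi|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}\le CV^{-\frac2n}\int_\Sigma|\nabla^\Sigma\phi|^2+\phi^2
\]
for $\phi$ compactly supported in $\Sigma\cap\mathbf B_1$. Since $\Delta_\Sigma(1+\omega)\ge-(n-1)(1+\omega)$, the standard Moser iteration with extrinsic cut-off functions yields
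\begin{equation}\label{mv}
\omega(o)\le\frac CV\int_{\Sigma\cap\mathbf B_{1/4}}(1+\omega).
\end{equation}

For $j=1,2,3$ choose Lipschitz functions $0\le\zeta_j\le1$ on $M$ with compact support in $B_{(j+1)/4}$, such that $\zeta_j=1$ on $B_{j/4}$ and $|\nabla\zeta_j|\le8$. Let $\Sigma'$ be the part of $\Sigma$ over $B_{3/4}\cap\{u>-2\}$, and let $\Sigma''$ be the part over $B_{1/2}\cap\{u>-1\}$.

First, test \eqref{mse} with $\zeta_3(u+2)_+$. Since $W\le1+|\nabla u|^2/W$, we obtain
\begin{equation}\label{area}
|\Sigma'|\le CV(1+u_*).
\end{equation}
Next, multiply \eqref{jac} by the square of $\zeta_2\min\{(u+2)_+,1\}$ and integrate over $\Sigma$. As $|\nabla^\Sigma u|\le1$, this gives
\[
\int_{\Sigma''}|\nabla^\Sigma\omega|^2\le C|\Sigma'| .
\]
Finally, test \eqref{mse} with $\zeta_1\,\omega\min\{(u+1)_+,2\}$. Using $\omega\le W$ and $|\nabla\omega|\le W|\nabla^\Sigma\omega|$, we find
\begin{align*}
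\int_{B_{1/4}\cap\{|u|<1\}}\omega\,\frac{|\nabla u|^2}W&\le C\int_{B_{1/2}\cap\{u>-1\}}(\omega+|\nabla\omega|)\\
&\le C\int_{\Sigma''}\big(1+|\nabla^\Sigma\omega|\big)\le C|\Sigma'| .
\end{align*}
Since $\omega W\le1+\omega|\nabla u|^2/W$, the integral in \eqref{mv} is at most $C(V+|\Sigma'|)$. By \eqref{area}, $\omega(o)\le C(1+u_*)$.

For the last assertion of the theorem, apply the estimate on $B_R(x)$ for any $x\in M$, and let $R\to\infty$. \qed

\medskip
Our method leaves two questions open. Can the function $\eta$ in Theorem \ref{thm1} be chosen with $|\nabla\eta|\le C(n)/R$? Does the $L^1$ form of the Michael--Simon inequality, which is stronger than Theorem \ref{thm2}, hold for hypersurfaces under a lower Ricci bound?

\end{document}
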